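\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\P{\mathsf{P}}
\def\ep{\varepsilon}
\def\slr{\mathrm{SL}_2(\R)}
\def\Res{\mathrm{Res}}

\begin{document}
\title{Entropy and cancellation for almost every cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for almost every parameter in a monotone family of H\"older $\slr$-valued cocycles over a subshift, cancellation in matrix products has to be paid for with entropy. For fiber-bunched cocycles, the entropy minus the Lyapunov exponent is an upper semi-continuous function of the invariant measure, and the coefficient of the exponent cannot be increased. We deduce the existence of equilibrium states for all powers $t\geq -1$ of the norm. We also prove the conjecture of Bochi and Morris that almost every pair of matrices resists impurities, and Simon's subshift conjecture for Schr\"odinger operators over uniquely ergodic subshifts of zero entropy.
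\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $A_1,\ldots,A_q$ be matrices in $\slr$, and consider a long product
\begin{equation}\label{eq: product}
A_{x_{n-1}}\cdots A_{x_1}A_{x_0}.
\end{equation}
If we cut \eqref{eq: product} into blocks, then its norm is at most the product of the norms of the blocks. It can be much smaller, because one block may carry vectors close to the direction contracted by the next. We call this \textit{cancellation}. For example, if $P$ is hyperbolic and $Q$ maps the expanding direction of $P$ to the contracting one, then $P^mQP^m$ stays bounded as $m\to\infty$. A single letter has destroyed all of the growth.

The natural setting for such products is that of a linear cocycle, generated by a continuous map $\A\colon\Sigma\to\slr$ on a subshift $(\Sigma,f)$. Each invariant measure $\mu$ has an entropy $h_\mu(f)$ and a top Lyapunov exponent $\lambda(\mu)\geq0$. Both are upper semi-continuous in $\mu$, and cancellation is the reason that $\lambda$ need not be continuous.

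Park \cite{Par20} proved that fiber-bunched cocycles which are typical in the sense of Bonatti and Viana \cite{BV04} are \textit{quasi-multiplicative}: the cancellation between any two blocks can be removed by inserting a suitable word of bounded length. From this he obtained the thermodynamic formalism of $t\log\|\A^n\|$ for $t\geq 0$, and showed that the Lyapunov spectrum is closed and convex. Quasi-multiplicativity produces words with large norm. It does not limit the words with small norm, and those are the words that govern negative values of $t$, the bottom of the Lyapunov spectrum, and uniform hyperbolicity.

In this paper we bound the cancellation in \textit{all} words, with nothing inserted. The example above shows that some cocycles have to be excluded, so we work with one-parameter families $(\A_\theta)_{\theta\in\Theta}$ that are \textit{monotone} (Definition \ref{defn: monotone}). The main examples are the family $R_\theta\A$, where $\A$ is any H\"older cocycle and $R_\theta$ is the rotation by $\theta$, and Schr\"odinger cocycles parametrized by the energy. A family has an explicit \textit{bunching exponent} $\kappa\in(0,1]$, which equals $1$ if the cocycles are locally constant or fiber-bunched. We write $\lambda_\theta$ for the Lyapunov exponent of $\A_\theta$.

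\begin{thmx}\label{thm: A}
Let $(\A_\theta)_{\theta\in\Theta}$ be a monotone family over a subshift, with bunching exponent $\kappa$.
\begin{enumerate}
\item For Lebesgue almost every $\theta$, the map $\mu\mapsto h_\mu(f)-\kappa\lambda_\theta(\mu)$ is upper semi-continuous on the space of invariant measures.
\item For $0<s<\kappa$, the set of $\theta$ for which $\mu\mapsto h_\mu(f)-s\lambda_\theta(\mu)$ is not upper semi-continuous has Hausdorff dimension at most $s/\kappa$.
\item For $\theta$ outside a set of Hausdorff dimension zero, if $\mu_n\to\mu$ and $h_{\mu_n}(f)\to h_\mu(f)$, then $\lambda_\theta(\mu_n)\to\lambda_\theta(\mu)$. In particular, $\lambda_\theta$ is continuous at every measure of zero entropy.
\end{enumerate}
\end{thmx}

The exceptional sets do not depend on the measures. When $\kappa=1$, the first statement says that whatever is lost in the exponent along a convergent sequence of measures is also lost in the entropy. Buzzi, Crovisier and Sarig \cite{BCS22} found a relation of this kind for the derivative of a $C^\infty$ surface diffeomorphism, where the entropy is created by the cocycle itself. Here the cocycle is unrelated to the base dynamics, and the relation comes from the choice of the parameter.

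Our first application is to thermodynamic formalism at negative parameters.

\begin{thmx}\label{thm: B}
~
\begin{enumerate}
\item In the setting of Theorem \ref{thm: A}, the following holds for almost every $\theta$. For every continuous $g\colon\Sigma\to\R$ and every $t\geq-\kappa$, the supremum of $h_\mu(f)+\int g\,d\mu+t\lambda_\theta(\mu)$ over invariant measures is attained by an ergodic measure.
\item For every $s>1$, there is a locally constant cocycle $\A$ over a full shift such that, in the family $R_\theta\A$, the map $\mu\mapsto h_\mu(f)-s\lambda_\theta(\mu)$ fails to be upper semi-continuous for every $\theta$.
\end{enumerate}
\end{thmx}

The second application returns to our opening example. A pair $(P,Q)$ with $P$ hyperbolic \textit{resists impurities} if there is $\ep>0$ such that the products of length $n$ with at most $\ep n$ factors $Q$ grow exponentially in $n$, at a uniform rate. The problem of finding such pairs with $Q$ elliptic goes back to Bochi and Fayad \cite{BF06}, and Bochi and Morris \cite{BM15} conjectured that almost every such pair has this property. For almost every $Q$, Fayad and Krikorian \cite{FK08} obtained exponential growth when there are at most $n^\gamma$ impurities with $\gamma<1/2$, and Avila and Roblin \cite{AR09} when there are $o(n/(\log n\log\log n))$ of them. We prove the conjecture in a stronger form: each impurity costs only a bounded factor.

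\begin{thmx}\label{thm: C}
Let $P\in\slr$ have spectral radius $\rho>1$, and let $B\in\slr$. For every $\theta$ outside a set of Hausdorff dimension zero, there is $C\geq1$ such that every product $W$ of $n-k$ factors $P$ and $k$ factors $Q=R_\theta B$, in any order, satisfies
$$\|W\|\geq C^{-k}\rho^n.$$
In particular, $(P,Q)$ resists impurities for Lebesgue almost every $Q\in\slr$.
\end{thmx}

It follows that the lower spectral radius is discontinuous on a set of positive Lebesgue measure (Corollary \ref{cor: lsr}).

The third application is to spectral theory. Let $\Sigma$ be a subshift whose alphabet is a finite subset of $\R$. For $x\in\Sigma$, consider the operator
$$(\mathcal H_xu)_n=u_{n+1}+u_{n-1}+x_nu_n$$
on $\ell^2(\Z)$, and let $\sigma(\Sigma)$ be the union of the spectra of these operators. Simon's subshift conjecture \cite{Sim05}, in its Schr\"odinger form, predicts that $\sigma(\Sigma)$ has zero Lebesgue measure when $\Sigma$ is minimal and aperiodic. Avila, Damanik and Zhang \cite{ADZ14} showed that this fails in general. The main positive result is due to Damanik and Lenz \cite{DL06}. It assumes Boshernitzan's condition, which implies unique ergodicity and forces the number of words of length $n$ to be $O(n)$ along a subsequence. See \cite{DL06b,CDFG22} for classes of examples. We only need the number of words to be subexponential. Let $L_E(\mu)$ denote the Lyapunov exponent at the energy $E$.

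\begin{thmx}\label{thm: D}
~
\begin{enumerate}
\item For almost every $E\in\sigma(\Sigma)$, some ergodic measure $\mu$ satisfies $L_E(\mu)\leq h_\mu(f)$.
\item Suppose that $\Sigma$ has zero topological entropy. Then for every $E\in\sigma(\Sigma)$ outside a set of Hausdorff dimension zero, some ergodic measure $\mu$ satisfies $L_E(\mu)=0$.
\item Suppose in addition that $\Sigma$ has no periodic points and at most countably many ergodic measures. Then $\sigma(\Sigma)$ has zero Lebesgue measure.
\end{enumerate}
\end{thmx}

For instance, every non-constant step function sampled along a minimal translation of a torus, or along a skew-shift, gives a spectrum of measure zero. No arithmetic condition is needed (Corollary \ref{cor: step}).

All four theorems rest on one estimate, Theorem \ref{thm: E}, whose proof can be summarized as follows. Cancellation corresponds to peaks in the graph of the logarithm of the norm along the orbit of a vector. A given word forms a peak of height $H$ only for parameters in a few intervals of length about $e^{-\kappa H}$. A union bound therefore controls the peaks of any one size. However, peaks of different sizes are nested, and adding up these bounds charges the same entropy once for each size. We avoid this loss by organizing the peaks into trees and counting trees and parameter intervals together, by induction on the height.

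The use of monotonicity to exclude parameters is classical; see \cite{AK15} for a systematic treatment and \cite{FK08,AR09} for the impurity problem. Exceptional sets of dimension zero appear in the work of Gorodetski and Kleptsyn \cite{GK21} on independent random products. Our notion of a peak is borrowed from persistent homology \cite{ELZ02}.

Section 2 describes the setting and states Theorem \ref{thm: E}. Section 3 collects the facts we need from thermodynamic formalism. Section 4 contains the proof of Theorem \ref{thm: E}. Theorems \ref{thm: A} and \ref{thm: B} are proved in Section 5, and Theorems \ref{thm: C} and \ref{thm: D} in Section 6.

\section{Preliminaries and statement of results}

\subsection{Symbolic dynamics}
A \textit{subshift} is a non-empty closed shift-invariant set $\Sigma\subset\{1,\ldots,q\}^\Z$, and $f$ denotes the left shift on it. We assume neither transitivity nor finite type. We use the metric $d(x,y)=2^{-k}$, where $k$ is the largest integer such that $x_i=y_i$ for $|i|<k$.

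Let $\L(n)$ be the set of words of length $n$ that occur in $\Sigma$, and let $\L=\bigcup_{n\geq0}\L(n)$; it includes the empty word. The length of $w\in\L$ is $|w|$, and its cylinder is
$$[w]:=\{x\in\Sigma\colon x_0\ldots x_{|w|-1}=w\}.$$
We write $\M(f)$ for the invariant probability measures with the weak-$*$ topology, and $S_ng=\sum_{k<n}g\circ f^k$.

\subsection{Cocycles}
For a continuous map $\A\colon\Sigma\to\slr$ and $n\geq1$, set
$$\A^n(x):=\A(f^{n-1}x)\cdots\A(x),\qquad \A^0(x):=I,\qquad \A^{-n}(x):=\A^n(f^{-n}x)^{-1}.$$
Norms are Euclidean, so that $\|M^{-1}\|=\|M\|\geq1$ for $M\in\slr$. The \textit{Lyapunov exponent} of $\mu\in\M(f)$ is
$$\lambda(\mu):=\lim_{n\to\infty}\frac1n\int\log\|\A^n\|\,d\mu.$$
The cocycle is \textit{uniformly hyperbolic} if $\liminf_{n\to\infty}\frac1n\min_x\log\|\A^n(x)\|>0$.

\subsection{Monotone families}
Let $\Theta\subset\R$ be a compact interval of positive length. Consider cocycles $\A_\theta$, $\theta\in\Theta$, such that $\A_\theta(x)$ and $\partial_\theta\A_\theta(x)$ are continuous on $\Theta\times\Sigma$, and such that for some $\alpha,C>0$,
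$$\|\A_\theta(x)-\A_\theta(y)\|\leq Cd(x,y)^\alpha\quad\text{for all }\theta,x,y.$$
The quadratic form
$$\omega_\theta(x,v):=\det\big(\A_\theta(x)v,\ \partial_\theta\A_\theta(x)v\big)$$
equals $\|\A_\theta(x)v\|^2$ times the angular speed of $\A_\theta(x)v$ with respect to $\theta$.

\begin{defn}\label{defn: monotone}
Such a family is \textit{monotone} if the following two conditions hold.
\begin{enumerate}
\item[(M1)] $\omega_\theta(x,v)\geq0$ for all $\theta,x,v$.
\item[(M2)] There are $r\in\N$ and $c>0$ such that, whenever $\|\A_\theta^k(x)v\|\leq\|v\|$ for all $|k|\leq r$, we have
$$\sum_{k=-r}^{r-1}\omega_\theta\big(f^kx,\A_\theta^k(x)v\big)\geq c\|v\|^2.$$
\end{enumerate}
We fix $\Lambda>0$ with $\|\A_\theta(x)\|^2\leq e^\Lambda$ for all $\theta$ and $x$, and define the \textit{bunching exponent} by
$$\kappa:=\min\Big\{1,\ \frac{\alpha\log2}{\Lambda}\Big\}.$$
\end{defn}

If every $\A_\theta$ is fiber-bunched, meaning that $\|\A_\theta(x)\|\|\A_\theta(x)^{-1}\|2^{-\alpha}<1$ for all $x$, then we can take $\kappa=1$. The same is true if $\A_\theta(x)$ depends on a fixed finite set of coordinates of $x$, since $\alpha$ is then arbitrary.

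\begin{ex}\label{ex: families}
The following families are monotone.
\begin{enumerate}
\item $\A_\theta=R_\theta\A$ with $\A$ H\"older. Here $\omega_\theta(x,v)=\|\A_\theta(x)v\|^2$, and the term $k=-1$ gives (M2).
\item The Schr\"odinger cocycle of a H\"older potential $V$ at the energy $E=-\theta$,
$$\A_\theta(x)=\begin{pmatrix}E-V(x)&-1\\1&0\end{pmatrix}.$$
Here $\omega_\theta(x,v)=v_1^2$, and the terms $k=-1,0$ in (M2) add up to $\|v\|^2$.
\item On $\{1,2\}^\Z$, let $\A_\theta(x)=P$ if $x_0=1$ and $\A_\theta(x)=R_\theta B$ if $x_0=2$, where $P$ is hyperbolic. Choose $r$ so that $\max(\|P^rv\|,\|P^{-r}v\|)>\|v\|$ for all $v\neq0$. If $v\neq0$ satisfies the hypothesis of (M2), then $x_k=2$ for some $-r\leq k<r$. The corresponding term is at least $e^{-r\Lambda}\|v\|^2$.
\end{enumerate}
\end{ex}

\subsection{Cancellation and the main theorem}
For $N,n\geq1$ we define
$$a_{\theta,N}(x):=\frac1N\log\|\A_\theta^N(x)\|\quad\text{and}\quad D_{\theta,N,n}(x):=S_na_{\theta,N}(x)-\log\|\A_\theta^n(x)\|.$$
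The sum $S_na_{\theta,N}$ is the growth predicted by the blocks of length $N$. Thus $D_{\theta,N,n}$ measures the cancellation that occurs at all scales between $N$ and $n$. The main theorem says that rewarding this cancellation does not raise the topological pressure $\P(g)$ of any potential $g$, in the limit $N\to\infty$.

\begin{thmx}\label{thm: E}
Let $(\A_\theta)_{\theta\in\Theta}$ be a monotone family, and let $0<s<\kappa$. There is a set $\E_s\subset\Theta$ with $\dim_H\E_s\leq s/\kappa$ such that for every $\theta\in\Theta\setminus\E_s$ and every continuous $g\colon\Sigma\to\R$,
\begin{equation}\label{eq: main}
\limsup_{N\to\infty}\ \limsup_{n\to\infty}\ \frac1n\log\sum_{w\in\L(n)}\ \sup_{x\in[w]}\exp\big(S_ng(x)+sD_{\theta,N,n}(x)\big)\leq\P(g).
\end{equation}
\end{thmx}

Throughout, we write $\E_0:=\bigcap_{0<s<\kappa}\E_s$. This set has Hausdorff dimension zero.

\begin{rem}
Both sides of \eqref{eq: main} are $1$-Lipschitz in $g$ for the uniform norm, so it is enough to check countably many $g$. In particular, for a locally constant cocycle $x\mapsto A_{x_0}$, the validity of \eqref{eq: main} is a Borel condition on $(A_1,\ldots,A_q)$. By Example \ref{ex: families} (1) and Fubini's theorem, the conclusions of Theorems \ref{thm: A} (1) and \ref{thm: B} (1) hold with $\kappa=1$ for Lebesgue almost every tuple in $\slr^q$.

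Cocycles in $\mathrm{GL}_2(\R)$ with positive determinant reduce to our setting after dividing by the square root of the determinant. We make no claim about orientation-reversing matrices or higher dimensions, where our monotonicity argument is not available.
\end{rem}

\section{Thermodynamic formalism}

\subsection{Additive potentials}
The \textit{pressure} of a continuous function $g$ on $\Sigma$ is
$$\P(g):=\lim_{n\to\infty}\frac1n\log\sum_{w\in\L(n)}\sup_{x\in[w]}e^{S_ng(x)}.$$
We use two standard facts. First, for every continuous $\phi$, every $\mu\in\M(f)$ and every $n\geq1$, Jensen's inequality gives
\begin{equation}\label{eq: jensen}
nh_\mu(f)+\int\phi\,d\mu\leq-\sum_{w\in\L(n)}\mu[w]\log\mu[w]+\int\phi\,d\mu\leq\log\sum_{w\in\L(n)}\sup_{x\in[w]}e^{\phi(x)}.
\end{equation}
Second, the entropy map of a subshift is upper semi-continuous, and hence \cite[Theorem 9.12]{Wal82}
\begin{equation}\label{eq: duality}
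h_\mu(f)=\inf\Big\{\P(g)-\int g\,d\mu\colon g\in C(\Sigma)\Big\}.
\end{equation}

\subsection{Powers of the norm}
By subadditivity,
\begin{equation}\label{eq: inf}
\lambda_\theta(\mu)=\inf_{N\geq1}\int a_{\theta,N}\,d\mu,
\end{equation}
so $\lambda_\theta$ is upper semi-continuous. Both $h_\mu(f)$ and $\lambda_\theta(\mu)$ are the averages of their values on the ergodic components of $\mu$.

An \textit{equilibrium state} for $g$ and the power $t$ of the norm is a measure maximizing $h_\mu(f)+\int g\,d\mu+t\lambda_\theta(\mu)$. For $t\geq0$ this function is upper semi-continuous, so equilibrium states exist. For $t<0$ the potential is superadditive and this argument breaks down. Rush \cite{Rus24} developed the theory for typical locally constant cocycles when $t$ is close to $0$. Mohammadpour and Quas \cite{MQ25} showed by example that equilibrium states need not be unique further into the negative range.

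\section{Cancellation}
In this section we prove Theorem \ref{thm: E}. We first bound the cancellation along an orbit in terms of peaks. We then show that a given word forms a high peak for very few parameters. The last subsection combines the two.

\subsection{Preliminary linear algebra}
Let $A_0,\ldots,A_{n-1}\in\slr$ satisfy $\|A_k\|^2\leq e^\Lambda$. The \textit{height function} of a unit vector $v$ is
$$b_k:=\log\|A_{k-1}\cdots A_0v\|^2,\qquad0\leq k\leq n.$$
We have $b_0=0$ and $|b_{k+1}-b_k|\leq\Lambda$. Set $C_0:=1+e^{\Lambda/2}$.

\begin{lem}\label{lem: triangular}
For $0\leq i<l\leq n$,
$$\log\|A_{l-1}\cdots A_i\|\leq\frac{b_i+b_l}2-\min_{i\leq k\leq l}b_k+\log\big(C_0(l-i)\big).$$
\end{lem}
\begin{proof}
At time $k$, use the positively oriented orthonormal basis whose first vector points along $A_{k-1}\cdots A_0v$. In these bases $A_k$ is upper triangular. Its diagonal entries are $e^{\pm(b_{k+1}-b_k)/2}$, and its corner entry $c_k$ satisfies $|c_k|\leq e^{\Lambda/2}$. The product has diagonal entries $e^{\pm(b_l-b_i)/2}$ and corner entry
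$$\sum_{k=i}^{l-1}e^{(b_l-b_{k+1})/2}\,c_k\,e^{(b_i-b_k)/2}.$$
Let $K=\exp\big(\frac{b_i+b_l}2-\min_{i\leq k\leq l}b_k\big)$. The diagonal entries are at most $K$, and the corner entry is at most $(l-i)e^{\Lambda/2}K$ in absolute value.
\end{proof}

\begin{lem}\label{lem: vector}
There is a unit vector whose height function satisfies $\min_kb_k\geq-\log(n+1)$.
\end{lem}
\begin{proof}
For $M\in\slr$, the quantity $\|Mv\|^{-2}$ is the derivative at $v$ of the induced map of the unit circle, so its average is $1$. Hence $\sum_{k=0}^ne^{-b_k}\leq n+1$ for some $v$.
\end{proof}

\subsection{Peaks}
Fix a height function $(b_k)_{0\leq k\leq n}$. A \textit{run at level $c$} is a maximal set of consecutive indices on which $b>c$.

\begin{defn}\label{defn: peak}
Let $H>0$. An index $k$ is an \textit{$H$-peak} if the run at level $b_k-H$ containing $k$ contains neither $0$ nor $n$, and $k$ is the first index at which $b$ attains its maximum on this run. If the run is $\{i+1,\ldots,l-1\}$, we call $[i,l]$ the \textit{interval} of the $H$-peak. We denote the number of $H$-peaks by $\nu(H)$.
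\end{defn}

If $H<H'$, then an $H'$-peak is also an $H$-peak. So $\nu$ is non-increasing, and it vanishes for $H>n\Lambda$.

\begin{lem}\label{lem: nested}
Let $k$ be an $H$-peak with interval $U$, and let $k'$ be an $H'$-peak with interval $U'$. Suppose that $H\leq H'$ and $(k,H)\neq(k',H')$. Then either $U$ and $U'$ have at most an endpoint in common, or $U\subset U'$ and $H<H'$.
\end{lem}
\begin{proof}
Write $U=[i,l]$ and $U'=[i',l']$. The levels of the two runs are $c=b_k-H$ and $c'=b_{k'}-H'$.

Suppose that the runs are disjoint, and say the first is to the left of the second. Then $i'\geq l-1$. If $i'=l-1$, then $c'<b_l\leq c<b_{l-1}\leq c'$, which is absurd. So $i'\geq l$.

If the runs meet, then one contains the other. The case $k=k'$ is clear. If $k\neq k'$, then the smaller run cannot contain the peak of the larger one, since that index would be the first maximum of both runs. So the inclusion is proper. The smaller run therefore has a strictly higher level, and its maximum is no higher. Its height is thus strictly smaller, which gives $U\subset U'$ and $H<H'$.
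\end{proof}

\begin{lem}\label{lem: descents}
Let $0\leq i_1\leq l_1\leq i_2\leq l_2\leq\ldots\leq l_m\leq n$, and let $H_*>0$. Then
$$\sum_{p=1}^m(b_{i_p}-b_{l_p})\leq mH_*+\int_{H_*}^\infty\nu(H)\,dH+\big(b_0-\min_kb_k\big).$$
\end{lem}
\begin{proof}
The left side is at most $mH_*+\int_\R\#\{p\colon b_{l_p}\leq c\leq b_{i_p}-H_*\}\,dc$.

Fix $c$. For each $p$ counted by the integrand, consider the run at level $c$ containing $i_p$. It ends before $l_p$, so these runs are distinct and do not contain $n$. At most one of them contains $0$, and this can only happen for $\min_kb_k\leq c<b_0$. In each of the others, the first maximum $k$ is a $(b_k-c)$-peak with $b_k-c\geq H_*$. Finally, by the change of variables $H=b_k-c$,
$$\int_\R\#\{k\colon b_k-c\geq H_*\text{ and $k$ is a $(b_k-c)$-peak}\}\,dc=\int_{H_*}^\infty\nu(H)\,dH.\qedhere$$
\end{proof}

From now on, the height function of $(\theta,x,v)$ is the one defined by $v$ and $A_k=\A_\theta(f^kx)$.

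\begin{prop}\label{prop: peaks}
For all $\theta$, $x$ and $n$ there is a unit vector $v$ such that the peaks of the height function of $(\theta,x,v)$ on $[0,n]$ satisfy, for all $N\leq n$ and $H_*>0$,
$$D_{\theta,N,n}(x)\leq\int_{H_*}^\infty\nu(H)\,dH+\frac nN\big(H_*+\log(C_0N)\big)+2N\Lambda+\log(n+1).$$
\end{prop}
\begin{proof}
Take $v$ from Lemma \ref{lem: vector}. For $0\leq i\leq n-N$, Lemma \ref{lem: triangular} gives
$$\log\|\A_\theta^N(f^ix)\|\leq\frac{b_{i+N}-b_i}2+\Big(b_i-\min_{i\leq k\leq i+N}b_k\Big)+\log(C_0N).$$
Sum this over the indices $i$ in one residue class modulo $N$; there are at most $n/N$ of them. The first terms telescope, and their sum is at most $\log\|\A_\theta^n(x)\|+N\Lambda$. The second terms are bounded by Lemma \ref{lem: descents}. Averaging over the $N$ residue classes, we get
$$\sum_{i=0}^{n-N}a_{\theta,N}(f^ix)\leq\log\|\A_\theta^n(x)\|+N\Lambda+\int_{H_*}^\infty\nu(H)\,dH+\frac nN\big(H_*+\log(C_0N)\big)+\log(n+1).$$
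The remaining terms of $S_na_{\theta,N}(x)$ contribute at most $N\Lambda/2$.
\end{proof}

\subsection{Resonant parameters}
\begin{defn}
For a non-empty word $w\in\L$ and $H>0$, let $\Res(w,H)$ be the set of $\theta\in\Theta$ with the following property: for some $x\in[w]$ and some unit vector $v$, the height function of $(\theta,x,v)$ on $[0,|w|]$ has an $H$-peak whose interval is all of $[0,|w|]$.
\end{defn}

The next proposition plays the role of a Wegner estimate. It is the only place where monotonicity and H\"older continuity are used.

\begin{prop}\label{prop: wegner}
For every $0<\kappa'<\kappa$ there is $C>0$ such that, for all $w$ and $H$, the set $\Res(w,H)$ can be covered by at most $C|w|^C$ intervals of length $e^{-\kappa'H}$.
\end{prop}
\begin{proof}
In this proof, $C$ and $c$ denote positive constants that depend only on the family and on $\kappa'$, and may change from line to line. Let $\ell=|w|$ and $\gamma=\frac13\min(\kappa',\kappa-\kappa')$, and let $c_0>0$ be a small constant to be chosen. If $\ell\geq c_0e^{\gamma H}$, then the whole of $\Theta$ can be covered as required. So we assume that
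\begin{equation}\label{eq: short}
\ell<c_0e^{\gamma H}.
\end{equation}

Fix a reference point $y\in[w]$. For $0\leq i\leq m\leq\ell$, write $W_{i,m}(\theta):=\A_\theta^{m-i}(f^iy)$. For $i<l$, let $\sigma_{i,l}(\theta)$ be the sum of the angular speeds of $W_{i,l}(\theta)e_1$ and $W_{i,l}(\theta)e_2$, where $e_1,e_2$ is the standard basis. Since all determinants equal $1$, the product rule shows that the angular speed of $W_{i,l}(\theta)u$ is
$$\frac{\Omega_{i,l}(\theta,u)}{\|W_{i,l}(\theta)u\|^2},\quad\text{where}\quad\Omega_{i,l}(\theta,u):=\sum_{m=i}^{l-1}\omega_\theta\big(f^my,W_{i,m}(\theta)u\big).$$
By (M1), $\Omega_{i,l}(\theta,\cdot)$ is a non-negative quadratic form. Its trace bounds its value at any unit vector $u$, so
\begin{equation}\label{eq: speed}
\sigma_{i,l}(\theta)\geq\frac{\Omega_{i,l}(\theta,u)}{\|W_{i,l}(\theta)\|^2}\geq0.
\end{equation}

Each factor of $W_{i,l}$ acts on lifted angles by an increasing map that commutes with the translation by $\pi$ and has bounded derivative in $\theta$. Therefore each factor adds at most a constant to the total angle through which a vector turns as $\theta$ crosses $\Theta$. Hence $\int_\Theta\sigma_{i,l}\leq C\ell$, and the function $\sigma:=\sum_{0\leq i<l\leq\ell}\sigma_{i,l}$ satisfies
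\begin{equation}\label{eq: winding}
\int_\Theta\sigma(\theta)\,d\theta\leq C\ell^3.
\end{equation}

\noindent\textbf{Claim}: let $\delta:=c_0\ell^{-3}e^{-\kappa'H}$. If $\theta\in\Res(w,H)$ and $\theta'\in\Theta$ satisfy $|\theta-\theta'|\leq\delta$, then $\sigma(\theta')\geq c\ell^{-2}e^{\kappa'H}$.

\begin{proof}[Proof of the claim]
Let $x$, $v$ and the $H$-peak $k$ be as in the definition of $\Res(w,H)$. Set $\beta_m:=b_m-b_k+H$. Then $\beta_m\leq H$ for all $m$, and $\beta_0,\beta_\ell\leq0$. Consequently $\beta_m\leq\Lambda\min(m,\ell-m)$. Since $x,y\in[w]$ and $\alpha\log2\geq\kappa\Lambda$, we obtain for $0\leq m<\ell$
\begin{equation}\label{eq: perturbation}
\|\A_{\theta'}(f^my)-\A_\theta(f^mx)\|\leq C\delta+C2^{-\alpha\min(m,\ell-m)}\leq C\delta+Ce^{-\kappa\beta_m}.
\end{equation}

Let $[i,l]$ be the interval of $k$ regarded as a $\kappa'H$-peak, and set $\eta_m:=\beta_m-(1-\kappa')H$. On $[i,l]$ we have $-\Lambda<\eta_m\leq\kappa'H$, while $\eta_i,\eta_l\leq0$ and $\eta_k=\kappa'H$. Let $M_m:=\A_\theta^{m-i}(f^ix)$. Lemma \ref{lem: triangular} and the definition of the height function give
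\begin{equation}\label{eq: M}
\|M_m\|\leq C\ell e^{\eta_m/2}\quad(i\leq m\leq l),\qquad\|M_k\|\geq e^{\kappa'H/2}.
\end{equation}

We compare $M_m$ with $W_m:=W_{i,m}(\theta')$. By induction on $m$,
$$W_m=M_m(I+Y_{m-1})\cdots(I+Y_i),\quad\text{where}\quad Y_m:=M_{m+1}^{-1}\big(\A_{\theta'}(f^my)-\A_\theta(f^mx)\big)M_m.$$
We have $\eta_m-\kappa\beta_m=(1-\kappa)\beta_m-(1-\kappa')H\leq-(\kappa-\kappa')H$. So \eqref{eq: perturbation}, \eqref{eq: M} and \eqref{eq: short} yield
$$\sum_{m=i}^{l-1}\|Y_m\|\leq C\ell^3\big(\delta e^{\kappa'H}+e^{-(\kappa-\kappa')H}\big)\leq C(c_0+c_0^3)\leq\frac12,$$
provided that $c_0$ is small. Thus $M_m^{-1}W_m$ has norm at most $2$. So does its inverse, because it lies in $\slr$. It follows that $\|W_l\|\leq C\ell$ and $\|W_k\|\geq\frac12e^{\kappa'H/2}$.

Let $u$ be a unit vector with $\|W_ku\|=\|W_k\|$, and let $m_*\in[i,l]$ maximize $\|W_mu\|$. At the two ends of $[i,l]$ this norm is at most $C\ell\leq Cc_0e^{\kappa'H/2}$, and in one step it changes by a factor of at most $e^{\Lambda/2}$. If $c_0$ is small, then $m_*$ is at distance at least $r$ from both ends. Applying (M2) to $\theta'$, the point $f^{m_*}y$ and the vector $W_{m_*}u$, we get
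$$\Omega_{i,l}(\theta',u)\geq c\|W_{m_*}u\|^2\geq ce^{\kappa'H}.$$
The claim now follows from \eqref{eq: speed}.
\end{proof}

We may assume that $c_0\leq\min(|\Theta|,1/4)$. By the claim, the integral of $\sigma$ over the $\delta$-neighborhood in $\Theta$ of any point of $\Res(w,H)$ is at least $c\ell^{-5}$. By \eqref{eq: winding}, a $2\delta$-separated subset of $\Res(w,H)$ has at most $C\ell^8$ points. The intervals of length $4\delta\leq e^{-\kappa'H}$ centered at the points of a maximal such subset cover $\Res(w,H)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: E}}
Fix $\kappa'\in(s,\kappa)$, a continuous function $g$, and $\ep>0$. We will find a set $Z$ with $\dim_HZ\leq s/\kappa'$ outside of which the left side of \eqref{eq: main} is at most $\P(g)+3\ep$. This is enough. Indeed, let $\E_s$ be the set of $\theta$ for which \eqref{eq: main} fails for some $g$. Letting $g$ range over a countable dense set and $\ep$ over a sequence tending to $0$, we get $\dim_H\E_s\leq s/\kappa'$, and $\kappa'$ is arbitrarily close to $\kappa$.

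\medskip\noindent\textbf{Step 1.} We fix the notation.
\begin{itemize}
\item Let $\psi(w):=\sup_{x\in[w]}\exp\big(S_{|w|}g(x)-|w|\P(g)\big)$, with $\psi=1$ on the empty word. Then $\psi(uw)\leq\psi(u)\psi(w)$ whenever $uw\in\L$. By the definition of the pressure,
$$1\leq T:=\sum_{w\in\L}\psi(w)e^{-\ep|w|}<\infty.$$
\item Let $\ep_0:=\ep$ and $\ep_j:=\ep_{j-1}+\ep/j^2$ for $j\geq1$. Then $\ep\leq\ep_j<3\ep$.
\item Let $\D_j$ be the partition of $\Theta$ into $2^{\lceil\kappa'j^2/\log2\rceil}$ intervals of equal length. This length lies between $\frac12|\Theta|e^{-\kappa'j^2}$ and $|\Theta|e^{-\kappa'j^2}$, and $\D_j$ refines $\D_{j-1}$.
\item Let $\chi_j(w,\theta):=1$ if the element of $\D_j$ containing $\theta$ meets $\Res(w,j^2)$, and $\chi_j(w,\theta):=0$ otherwise. By Proposition \ref{prop: wegner}, there is $C_1$ such that $\chi_j(w,\cdot)$ is non-zero on at most $C_1|w|^{C_1}$ elements of $\D_j$.
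\item Choose $C_2\geq1$ such that, for all $j,\ell\geq1$,
\begin{equation}\label{eq: absorb}
C_1\ell^{C_1}e^{-\ep_j\ell}\leq C_2j^{2C_1}e^{-\ep_{j-1}\ell}.
\end{equation}
\item Let $j_0\geq1$ be any integer with $2^{1-j_0}T\leq1/2$. The constants above do not depend on $j_0$.
\end{itemize}

\medskip\noindent\textbf{Step 2.} We define weights $X_j(w,\theta)$ and $F_j(w,\theta)$ by induction on $j\geq j_0$, omitting $\theta$ from the notation. The reader may think of $X_j$ as counting the ways to read $w$ as a single peak of height $j^2$ with a tree of lower peaks inside it, and of $F_j$ as counting forests of such trees.

For non-empty $w$, set $X_{j_0}(w):=e^{s(2j_0+1)}\chi_{j_0}(w)$, and for $j>j_0$,
\begin{equation}\label{eq: X}
X_j(w):=e^{s(2j+1)}\chi_j(w)\sum_{w=uw'u'}F_{j-1}(u)\,X_{j-1}(w')\,F_{j-1}(u').
\end{equation}
For every $w\in\L$, set
\begin{equation}\label{eq: F}
F_j(w):=\sum_{m\geq0}\ \sum_{w=u_0w_1u_1\ldots w_mu_m}\ \prod_{p=1}^m\Big(\sum_{i=j_0}^jX_i(w_p)\Big).
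\end{equation}
In these factorizations the words $w'$ and $w_p$ are non-empty, and the other words may be empty. As functions of $\theta$, both $X_j$ and $F_j$ are constant on the elements of $\D_j$. Note that the sum in \eqref{eq: X} is constant on the elements of the coarser partition $\D_{j-1}$.

Define
$$\xi_j(\theta):=\sum_{w}\psi(w)e^{-\ep_j|w|}X_j(w,\theta)\in[0,\infty],$$
where $w$ ranges over the non-empty words in $\L$. Define the sets of good parameters by $G_{j_0-1}:=\Theta$ and
$$G_j:=\{\theta\in G_{j-1}\colon\xi_j(\theta)\leq2^{-j}\}.$$
Each $G_j$ is a union of elements of $\D_j$. Since $\psi$ is submultiplicative and $\ep_j$ is increasing, \eqref{eq: F} shows that for $j\geq j_0$ and $\theta\in G_j$,
\begin{equation}\label{eq: forest}
\sum_{w\in\L}\psi(w)e^{-\ep_j|w|}F_j(w,\theta)\leq\sum_{m\geq0}T^{m+1}\Big(\sum_{i=j_0}^j\xi_i(\theta)\Big)^m\leq2T.
\end{equation}

\medskip\noindent\textbf{Step 3.} We count the intervals discarded at each stage. Let
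$$\Xi_j:=\sum_{\Delta\in\D_j,\ \Delta\subset G_{j-1}}\xi_j(\Delta).$$
Let $j>j_0$, and let $\Delta'\in\D_{j-1}$ be contained in $G_{j-1}$. We sum \eqref{eq: X} over the elements $\Delta\in\D_j$ contained in $\Delta'$. Only the factor $\chi_j(w)$ depends on $\Delta$, and its sum is at most $C_1|w|^{C_1}$. Using \eqref{eq: absorb}, the submultiplicativity of $\psi$, and \eqref{eq: forest} for $j-1$, we obtain
$$\sum_{\Delta\subset\Delta'}\xi_j(\Delta)\leq e^{s(2j+1)}\,C_2j^{2C_1}\,(2T)^2\,\xi_{j-1}(\Delta').$$
Set $C_3:=4T^2C_2$. Since $G_{j-1}\subset G_{j-2}$, summing over $\Delta'$ gives
$$\Xi_j\leq e^{s(2j+1)}C_3j^{2C_1}\,\Xi_{j-1}.$$
In the same way, $\Xi_{j_0}\leq e^{s(2j_0+1)}C_3j_0^{2C_1}$. Hence
$$\Xi_j\leq e^{s(j+1)^2}\big(C_3j^{2C_1}\big)^j\quad\text{for all }j\geq j_0.$$
The set $G_{j-1}\setminus G_j$ therefore consists of at most $2^j\Xi_j\leq e^{sj^2+O(j\log(j+1))}$ elements of $\D_j$, where the implied constant does not depend on $j_0$.

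Let $Z(j_0):=\Theta\setminus\bigcap_jG_j$. For $\zeta>s/\kappa'$, the $\zeta$-dimensional Hausdorff content of $Z(j_0)$ is at most
$$\sum_{j\geq j_0}e^{sj^2+O(j\log(j+1))}\big(|\Theta|e^{-\kappa'j^2}\big)^\zeta,$$
which tends to $0$ as $j_0\to\infty$. So the intersection $Z$ of the sets $Z(j_0)$ over all admissible $j_0$ satisfies $\dim_HZ\leq s/\kappa'$.

\medskip\noindent\textbf{Step 4.} Fix $\theta\notin Z$, and fix $j_0$ with $\theta\notin Z(j_0)$. The weights $F_j(w)$ increase with $j$; let $F(w)$ be their supremum. By \eqref{eq: forest} and monotone convergence,
\begin{equation}\label{eq: total}
\sum_{w\in\L(n)}\psi(w)F(w)\leq2Te^{3\ep n}\quad\text{for all }n.
\end{equation}

Let $w\in\L(n)$ and $x\in[w]$, and let $v$ be given by Proposition \ref{prop: peaks}. We claim that
\begin{equation}\label{eq: reading}
F(w)\geq\exp\Big(s\sum_{j\geq j_0}(2j+1)\nu(j^2)\Big).
\end{equation}

For each $j\geq j_0$ and each $j^2$-peak, we say that its interval is a \textit{marked interval of rank $j$}. For an integer interval $U=[i,l]\subset[0,n]$, let $w_U:=x_i\ldots x_{l-1}$. Let $\pi_j(U)$ be the product of the factors $e^{s(2j'+1)}$ over all marked intervals of rank $j'\leq j$ contained in $U$. We show by induction on $j$ that
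\begin{enumerate}
\item[(a)] $X_j(w_U)\geq\pi_j(U)$ for every marked interval $U$ of rank $j$;
\item[(b)] $F_j(w_U)\geq\pi_j(U)$ for every integer interval $U\subset[0,n]$.
\end{enumerate}

Let $U$ be a marked interval of rank $j$. Then $\theta\in\Res(w_U,j^2)$, so $\chi_j(w_U)=1$. By Lemma \ref{lem: nested}, $U$ contains no other marked interval of rank $j$. This proves (a) for $j=j_0$. If $j>j_0$, then the peak of $U$ also defines a marked interval $U'\subset U$ of rank $j-1$. By Lemma \ref{lem: nested}, every marked interval of rank at most $j-1$ in $U$ lies in $U'$ or in one of the two intervals on either side of $U'$. Keeping only the term $w'=w_{U'}$ at this position in \eqref{eq: X}, we obtain (a) from the inductive hypotheses.

For (b), consider the marked intervals of rank at most $j$ in $U$ that are maximal for inclusion. If one interval is marked with several ranks up to $j$, keep the highest. By Lemma \ref{lem: nested}, these intervals overlap at most in endpoints. Moreover, every marked interval of rank at most $j$ in $U$ lies in exactly one of them and has no higher rank. They determine one term of \eqref{eq: F}, and (a) shows that this term is at least $\pi_j(U)$. This completes the induction. Taking $U=[0,n]$ and $j$ large gives \eqref{eq: reading}.

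Since $\nu$ is non-increasing, $\int_{j_0^2}^\infty\nu(H)\,dH\leq\sum_{j\geq j_0}(2j+1)\nu(j^2)$. So Proposition \ref{prop: peaks} with $H_*=j_0^2$, together with \eqref{eq: reading}, gives for $n\geq N$
$$\sup_{x\in[w]}e^{S_ng(x)+sD_{\theta,N,n}(x)}\leq e^{n\P(g)}\psi(w)F(w)\exp\Big(\frac{sn}N\big(j_0^2+\log(C_0N)\big)+2sN\Lambda+s\log(n+1)\Big).$$
We sum over $w\in\L(n)$ and use \eqref{eq: total}. The inner upper limit in \eqref{eq: main} is then at most
$$\P(\Phi_N):=\P(g)+3\ep+\frac sN\big(j_0^2+\log(C_0N)\big),$$
where the symbol on the left merely names this bound. As $j_0$ does not depend on $N$, the bound tends to $\P(g)+3\ep$ when $N\to\infty$. This proves Theorem \ref{thm: E}.\qed

\section{Semi-continuity of the Lyapunov exponent}

\subsection{Proof of Theorem \ref{thm: A}}
We use Theorem \ref{thm: E} through the following lemma, which bounds the norm from below by a Birkhoff sum adapted to a given measure.

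\begin{lem}\label{lem: minorant}
Let $0<s<\kappa$ and $\theta\notin\E_s$. For every $\mu\in\M(f)$ and $\ep>0$, there is a continuous function $\phi$ such that
$$\int\phi\,d\mu\geq s\lambda_\theta(\mu)-h_\mu(f)-\ep$$
and, for all sufficiently large $n$,
\begin{equation}\label{eq: minorant}
\sum_{w\in\L(n)}\sup_{x\in[w]}e^{S_n\phi(x)}\|\A_\theta^n(x)\|^{-s}\leq1.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq: duality}, there is $g$ with $\P(g)-\int g\,d\mu\leq h_\mu(f)+\ep/2$. By Theorem \ref{thm: E}, there is $N$ for which the inner upper limit in \eqref{eq: main} is less than $\P(g)+\ep/2$. Set
$$\phi:=g+sa_{\theta,N}-\P(g)-\ep/2.$$
Then \eqref{eq: minorant} holds for large $n$, and the bound on $\int\phi\,d\mu$ follows from \eqref{eq: inf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Let $\theta\notin\E_s$, and let $\mu$, $\ep$ and $\phi$ be as in Lemma \ref{lem: minorant}. For any $\mu'\in\M(f)$, apply \eqref{eq: jensen} to the function $S_n\phi-s\log\|\A_\theta^n\|$, divide by $n$, and let $n\to\infty$. By \eqref{eq: minorant},
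$$h_{\mu'}(f)-s\lambda_\theta(\mu')\leq-\int\phi\,d\mu'.$$
The right side is continuous in $\mu'$, and at $\mu'=\mu$ it is at most $h_\mu(f)-s\lambda_\theta(\mu)+\ep$. This proves (2).

For (1), choose $s_k\uparrow\kappa$ with $s_k<\kappa$. Each $\E_{s_k}$ has zero Lebesgue measure. Outside their union, $h-\kappa\lambda_\theta$ is the uniform limit of the upper semi-continuous functions $h-s_k\lambda_\theta$.

For (3), let $\theta\notin\E_0$, so that $\theta\notin\E_s$ for some $s>0$. If $\mu_n\to\mu$ and the entropies converge, then the upper semi-continuity of $h-s\lambda_\theta$ gives $\liminf\lambda_\theta(\mu_n)\geq\lambda_\theta(\mu)$. The bound $\limsup\lambda_\theta(\mu_n)\leq\lambda_\theta(\mu)$ follows from \eqref{eq: inf}. If $h_\mu(f)=0$, then the entropies converge automatically, by upper semi-continuity.
\end{proof}

The same lemma controls individual orbit segments.

\begin{prop}\label{prop: orbits}
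Let $0<s<\kappa$ and $\theta\notin\E_s$.
\begin{enumerate}
\item Suppose that $n_k\to\infty$, $x^{(k)}\in\Sigma$, and $\frac1{n_k}\sum_{i<n_k}\delta_{f^ix^{(k)}}\to\mu$. Then
$$\liminf_{k\to\infty}\frac1{n_k}\log\|\A_\theta^{n_k}(x^{(k)})\|\geq\lambda_\theta(\mu)-\frac{h_\mu(f)}s.$$
\item If $s\lambda_\theta(\mu)>h_\mu(f)$ for every $\mu\in\M(f)$, then $\A_\theta$ is uniformly hyperbolic.
\end{enumerate}
\end{prop}
\begin{proof}
Every term of \eqref{eq: minorant} is at most $1$. So $s\log\|\A_\theta^n(x)\|\geq S_n\phi(x)$ for all $x$ and all large $n$, which gives (1).

If $\A_\theta$ is not uniformly hyperbolic, then there are orbit segments, with lengths tending to infinity, along which the growth rate of the norm tends to $0$. A subsequence of their empirical measures converges to some $\mu\in\M(f)$. By (1), $s\lambda_\theta(\mu)\leq h_\mu(f)$.
\end{proof}

\subsection{Equilibrium states and proof of Theorem \ref{thm: B}}
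\begin{proof}[Proof of Theorem \ref{thm: B} (1)]
Let $\theta$ satisfy the conclusion of Theorem \ref{thm: A} (1). For $-\kappa\leq t\leq0$, the function $h+t\lambda_\theta$ is a convex combination of $h$ and $h-\kappa\lambda_\theta$. Hence $h+t\lambda_\theta$ is upper semi-continuous for every $t\geq-\kappa$. It follows that the supremum is attained on the compact set $\M(f)$, and almost every ergodic component of a maximizing measure is maximizing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B} (2)]
Let $L\geq1$ satisfy $(s-1)L>4+3s$, and let $q=\lceil\pi e^L\rceil$. On the full shift with $q$ symbols, define
$$\A(x):=\begin{pmatrix}e^{L/2}&0\\0&e^{-L/2}\end{pmatrix}R_{x_0\pi/q}.$$
Fix $\theta$. For a unit vector $v$, we have $\|\A_\theta(x)v\|^2=e^L\cos^2\varphi+e^{-L}\sin^2\varphi$, where $\varphi$ is the argument of $R_{x_0\pi/q}v$. As $x_0$ varies, $\varphi$ takes $q$ equally spaced values modulo $\pi$. Call a step \textit{expanding} if it multiplies the squared norm by a factor in $[e^L/2,e^L]$, and \textit{contracting} if the factor is in $[e^{-L},2e^{-L}]$. For every $v$, at least $q/3$ symbols give an expanding step, and at least one gives a contracting step.

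For $\tau\in\N$, let $\Sigma_\tau$ be the set of one-sided sequences along which some vector alternately takes $\tau$ expanding and $\tau$ contracting steps, starting at any phase of this cycle. This is a one-sided subshift with at least $(q/3)^{\tau m}$ words of length $2\tau m$. It therefore carries an ergodic measure of entropy at least $\frac12\log(q/3)\geq L/2$. Let $\mu_\tau\in\M(f)$ be its natural extension.

Over one cycle, the squared norm of the vector changes by a factor between $2^{-\tau}$ and $2^\tau$. By Oseledets' theorem, at almost every point all non-zero vectors have exponent $\pm\lambda_\theta(\mu_\tau)$. Hence $\lambda_\theta(\mu_\tau)\leq1$, and
$$h_{\mu_\tau}(f)-s\lambda_\theta(\mu_\tau)\geq\frac L2-s.$$

Now let $N<\tau$. From a proportion at least $1-N/\tau$ of the positions in a cycle, the next $N$ steps are all of the same type. At such positions $a_{\theta,N}\geq(L-1)/2$. By \eqref{eq: inf}, any accumulation point $\mu$ of $\mu_\tau$ as $\tau\to\infty$ has $\lambda_\theta(\mu)\geq(L-1)/2$. Since $h_\mu(f)\leq\log q\leq L+2$, the choice of $L$ gives
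$$h_\mu(f)-s\lambda_\theta(\mu)\leq L+2-\frac{s(L-1)}2<\frac L2-s.$$
So upper semi-continuity fails at $\mu$.
\end{proof}

\section{Other applications of Theorem \ref{thm: E}}

\subsection{Impurities and proof of Theorem \ref{thm: C}}
\begin{proof}[Proof of Theorem \ref{thm: C}]
Consider the family in Example \ref{ex: families} (3) with $\Theta=[0,2\pi]$, and let $\theta\notin\E_0$. Along any sequence of products with $n\to\infty$ and $k/n\to0$, the empirical measures converge to the Dirac measure at the fixed point $\ldots111\ldots$. This measure has entropy $0$ and exponent $\log\rho$. By Proposition \ref{prop: orbits} (1), we have $\liminf\frac1n\log\|W\|\geq\log\rho$ along every such sequence.

Conjugating both matrices changes all norms by a bounded factor, and signs play no role. So we may assume that $P=\mathrm{diag}(\rho,\rho^{-1})$, after adjusting $\Lambda$. By the previous paragraph, there are $\ep>0$ and $n_0$ such that
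\begin{equation}\label{eq: resist}
\|W\|\geq\rho^{n/2}\quad\text{whenever }n\geq n_0\text{ and }k\leq\ep n.
\end{equation}
This already shows that $(P,Q)$ resists impurities. We now upgrade \eqref{eq: resist} to the stated bound, which is trivial for $k=0$.

Let $W$ be any product with $k\geq1$, and let its factors occupy the times $0,\ldots,n-1$. Extend the sequence of factors by $P$ in both directions, and let $(b_m)_{m\in\Z}$ be the height function of $e_1$. Then $b_m=2m\log\rho$ for $m\leq0$. The vector $We_1$ is not parallel to $e_2$, since otherwise $P^mWP^m$ would stay bounded, contradicting \eqref{eq: resist}. Hence $b_m\to\infty$ as $m\to\infty$.

Call $m$ a \textit{record} if $b_l\geq b_m$ for all $l\geq m$. There are records arbitrarily far in both directions. Call $[m,m']$ a \textit{gap} if $m<m'$ are consecutive records with $m'>m+1$. For $m<l<m'$, the minimum of $b$ on $[l,\infty)$ is $b_{m'}$, and $l$ is not a record. Therefore
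$$b_m\leq b_{m'}<b_l\quad(m<l<m'),\qquad\text{and}\qquad b_{m'}<b_{m+1}\leq b_m+\Lambda.$$
By Lemma \ref{lem: triangular}, the product of the factors in a gap of length $\ell$ has norm at most $C_0e^{\Lambda/2}\ell$. By \eqref{eq: resist}, if $\ell$ exceeds a certain constant, then the gap contains more than $\ep\ell$ factors $Q$. Also, every gap contains at least one factor $Q$, because $e^{b_l}$ is a convex function of $l$ along a block of factors $P$. So the total length of the gaps is $O(k)$. Here and below, the implied constants depend only on $P$ and $Q$.

The steps that lie in a gap or apply $Q$ are thus $O(k)$ in number, and each changes $b$ by at least $-\Lambda$. Every other step applies $P$ and does not decrease $b$. A step that applies $P$ to the vector $(v_1,v_2)$ changes $b$ by at least $2\log\rho-\log(1+v_2^2/v_1^2)$. If it does not decrease $b$, then $v_2^2\leq\rho^2v_1^2$, and each further factor $P$ multiplies $v_2^2/v_1^2$ by $\rho^{-4}$. So, within one block of factors $P$, these steps fall short of $2\log\rho$ by a total of at most $\sum_{j\geq0}\log(1+\rho^{2-4j})$. There are at most $k+1$ such blocks in $W$. We conclude that
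$$2\log\|W\|\geq b_n\geq2n\log\rho-O(k).$$

The last statement of the theorem follows from Fubini's theorem.
\end{proof}

The \textit{lower spectral radius} of a pair of matrices is $\check\rho:=\lim_{n\to\infty}\min_W\|W\|^{1/n}$, where $W$ ranges over the products of length $n$. The link between impurities and the discontinuities of $\check\rho$ is due to Bochi and Morris \cite{BM15}.

\begin{cor}\label{cor: lsr}
There is a set of pairs in $\mathrm{GL}_2^+(\R)^2$ of positive Lebesgue measure at which $\check\rho$ is discontinuous and equals the spectral radius of the first matrix.
\end{cor}
\begin{proof}
By Theorem \ref{thm: C} and Fubini's theorem, a single constant $C$ works for a positive measure set of pairs $(P,Q)$ with $P$ hyperbolic and $Q$ elliptic. The pairs $(aP,bQ)$ with $a>0$ and $b\geq Ca$ then form a set of positive measure, and they satisfy $\check\rho(aP,bQ)=a\rho$.

On the other hand, $Q$ is conjugate to a rotation. By changing its angle arbitrarily little, we obtain $Q'$ such that some power $(Q')^k$ maps the expanding direction of $P$ to the contracting one. Then $P^m(Q')^kP^m$ is bounded in $m$, and so $\check\rho(aP,bQ')\leq a<a\rho$.
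\end{proof}

\subsection{Schr\"odinger operators and proof of Theorem \ref{thm: D}}
We use Example \ref{ex: families} (2) with $V(x)=x_0$, on an interval of energies containing $\sigma(\Sigma)$. Here $\kappa=1$. We index the cocycles and the exceptional sets by $E$ instead of $\theta=-E$. We need two classical results.
\begin{itemize}
\item (Johnson \cite{Joh86}; see also \cite{Zha20}.) If the cocycle at the energy $E$ is uniformly hyperbolic, then $E$ is not in the spectrum of $\mathcal H_x$ for any $x\in\Sigma$.
\item (Kotani \cite{Kot89}.) If $\mu$ is an ergodic measure on a subshift over a finite subset of $\R$, and $\mu$ is not carried by a periodic orbit, then $\{E\colon L_E(\mu)=0\}$ has zero Lebesgue measure.
\end{itemize}
The strategy of combining these two results with uniform growth of the cocycle is due to Lenz \cite{Len02}. What is new here is the source of the uniform growth.

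\begin{proof}[Proof of Theorem \ref{thm: D}]
(1) Almost every $E$ lies outside all of the sets $\E_{1-1/k}$, $k\geq2$. For such $E$, the function $h-L_E$ is upper semi-continuous, as in the proof of Theorem \ref{thm: A}. Suppose that it is negative at every ergodic measure. Then it is negative on all of $\M(f)$, and so its maximum is negative. Since $L_E$ is bounded, $h-sL_E$ is also negative for $s=1-1/k$ with $k$ large. By Proposition \ref{prop: orbits} (2) and Johnson's theorem, $E\notin\sigma(\Sigma)$.

(2) Let $E\notin\E_0$, so that $E\notin\E_s$ for some $s>0$. If $L_E$ is positive at every ergodic measure, then $sL_E(\mu)>0=h_\mu(f)$ for all $\mu\in\M(f)$. As before, $E\notin\sigma(\Sigma)$.

(3) By (2), $\sigma(\Sigma)$ is contained in the union of $\E_0$ and the sets $\{E\colon L_E(\mu)=0\}$ with $\mu$ ergodic. There are countably many of these sets, and each has zero measure by Kotani's theorem.
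\end{proof}

\begin{cor}\label{cor: step}
Let $S$ be a uniquely ergodic homeomorphism of a compact metric space $Y$, with invariant measure $m$. Suppose that $m$ has zero entropy and is ergodic for every positive power of $S$. Let $\varphi\colon Y\to\R$ take finitely many values, be continuous at $m$-almost every point, and not be $m$-almost everywhere constant. Then for every $y\in Y$, the Schr\"odinger operator with potential $(\varphi(S^ny))_{n\in\Z}$ has spectrum of zero Lebesgue measure.
\end{cor}
\begin{proof}
Write $\iota(y):=(\varphi(S^ny))_{n\in\Z}$. Let $\Gamma$ be the closure of the graph of $\iota$, and let $\Sigma$ be the projection of $\Gamma$ to the space of sequences. Every invariant measure on $\Sigma$ lifts to an invariant measure on $\Gamma$, whose projection to $Y$ must be $m$. For $m$-almost every $y$, the function $\varphi$ is continuous at every point of the orbit of $y$, and then the fiber of $\Gamma$ over $y$ is a single point. Hence $\iota_*m$ is the only invariant measure on $\Sigma$, and $\Sigma$ has zero topological entropy.

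If $\Sigma$ had a point of period $p$, then $\iota_*m$ would be carried by its orbit. Then $\varphi\circ S^p=\varphi$ almost everywhere, which contradicts the ergodicity of $S^p$. So Theorem \ref{thm: D} (3) applies.
\end{proof}

The corollary applies to every minimal translation of a torus, with $\varphi$ any non-constant step function whose pieces are polytopes. By Furstenberg's theorem on skew-shifts \cite{Fur61}, it also applies to the potential $\varphi(p(n)\bmod1)$, for every real polynomial $p$ of positive degree with irrational leading coefficient and every non-constant step function $\varphi$ on the circle.

\begin{thebibliography}{CDFG22}

\bibitem[ADZ14]{ADZ14} A. Avila, D. Damanik, and Z. Zhang, \emph{Singular density of states measure for subshift and quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. \textbf{330} (2014), 469--498.

\bibitem[AK15]{AK15} A. Avila and R. Krikorian, \emph{Monotonic cocycles}, Invent. Math. \textbf{202} (2015), 271--331.

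\bibitem[AR09]{AR09} A. Avila and T. Roblin, \emph{Uniform exponential growth for some $\mathrm{SL}(2,\R)$ matrix products}, J. Mod. Dyn. \textbf{3} (2009), 549--554.

\bibitem[BCS22]{BCS22} J. Buzzi, S. Crovisier, and O. Sarig, \emph{Continuity properties of Lyapunov exponents for surface diffeomorphisms}, Invent. Math. \textbf{230} (2022), 767--849.

\bibitem[BF06]{BF06} J. Bochi and B. Fayad, \emph{Dichotomies between uniform hyperbolicity and zero Lyapunov exponents for $\mathrm{SL}(2,\R)$ cocycles}, Bull. Braz. Math. Soc. \textbf{37} (2006), 307--349.

\bibitem[BM15]{BM15} J. Bochi and I. D. Morris, \emph{Continuity properties of the lower spectral radius}, Proc. Lond. Math. Soc. \textbf{110} (2015), 477--509.

\bibitem[BV04]{BV04} C. Bonatti and M. Viana, \emph{Lyapunov exponents with multiplicity 1 for deterministic products of matrices}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1295--1330.

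\bibitem[CDFG22]{CDFG22} J. Chaika, D. Damanik, J. Fillman, and P. Gohlke, \emph{Zero measure spectrum for multi-frequency Schr\"odinger operators}, J. Spectr. Theory \textbf{12} (2022), 573--590.

\bibitem[DL06a]{DL06} D. Damanik and D. Lenz, \emph{A condition of Boshernitzan and uniform convergence in the multiplicative ergodic theorem}, Duke Math. J. \textbf{133} (2006), 95--123.

\bibitem[DL06b]{DL06b} D. Damanik and D. Lenz, \emph{Zero-measure Cantor spectrum for Schr\"odinger operators with low-complexity potentials}, J. Math. Pures Appl. \textbf{85} (2006), 671--686.

\bibitem[ELZ02]{ELZ02} H. Edelsbrunner, D. Letscher, and A. Zomorodian, \emph{Topological persistence and simplification}, Discrete Comput. Geom. \textbf{28} (2002), 511--533.

\bibitem[FK08]{FK08} B. Fayad and R. Krikorian, \emph{Exponential growth of product of matrices in $\mathrm{SL}(2,\R)$}, Nonlinearity \textbf{21} (2008), 319--323.

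\bibitem[Fur61]{Fur61} H. Furstenberg, \emph{Strict ergodicity and transformation of the torus}, Amer. J. Math. \textbf{83} (1961), 573--601.

\bibitem[GK21]{GK21} A. Gorodetski and V. Kleptsyn, \emph{Parametric Furstenberg theorem on random products of $\mathrm{SL}(2,\R)$ matrices}, Adv. Math. \textbf{378} (2021), 107522.

\bibitem[Joh86]{Joh86} R. Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations \textbf{61} (1986), 54--78.

\bibitem[Kot89]{Kot89} S. Kotani, \emph{Jacobi matrices with random potentials taking finitely many values}, Rev. Math. Phys. \textbf{1} (1989), 129--133.

\bibitem[Len02]{Len02} D. Lenz, \emph{Singular spectrum of Lebesgue measure zero for one-dimensional quasicrystals}, Comm. Math. Phys. \textbf{227} (2002), 119--130.

\bibitem[MQ25]{MQ25} R. Mohammadpour and A. Quas, \emph{Non-unique equilibrium measures and freezing phase transitions for matrix cocycles for negative $t$}, preprint, 2025.

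\bibitem[Par20]{Par20} K. Park, \emph{Quasi-multiplicativity of typical cocycles}, Comm. Math. Phys. \textbf{376} (2020), 1957--2004; arXiv:1903.03928.

\bibitem[Rus24]{Rus24} T. Rush, \emph{On the superadditive pressure for 1-typical, one-step, matrix-cocycle potentials}, Comm. Math. Phys. \textbf{405} (2024).

\bibitem[Sim05]{Sim05} B. Simon, \emph{Orthogonal polynomials on the unit circle. Part 2: Spectral theory}, Amer. Math. Soc., 2005.

\bibitem[Wal82]{Wal82} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem[Zha20]{Zha20} Z. Zhang, \emph{Uniform hyperbolicity and its relation with spectral analysis of 1D discrete Schr\"odinger operators}, J. Spectr. Theory \textbf{10} (2020), 1471--1517.

\end{thebibliography}
\end{document}
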